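\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{tikz-cd}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\Surf}{\mathsf{Surf}}
\newcommand{\SBr}{\mathsf{SBr}}
\newcommand{\Arc}{\mathsf{Arc}}
\newcommand{\Per}{\mathsf{Per}}
\newcommand{\KPer}{\mathsf{KPer}}
\newcommand{\Tpoly}{T_{\rm poly}}
\newcommand{\Dpoly}{D_{\rm poly}}
\newcommand{\din}{\partial_{\rm in}}
\newcommand{\fn}{\mathfrak n}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
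\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}{Definition}

\begin{document}

\title{BV Formality in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local Formality Theorem for the action of the moduli spaces of Riemann surfaces of all genera on Hochschild cochains. We compute the resulting operations on multivector fields and find new ones in every genus. As a consequence, odd spheres and simply connected compact Lie groups have non-trivial rational string topology operations in every genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hochschild-Kostant-Rosenberg (HKR) map identifies the multivector fields $\Tpoly$ of a manifold with the cohomology of its complex $\Dpoly$ of multidifferential operators. Formality theorems say how much of the structure of $\Dpoly$ this identification can be made to respect. M. Kontsevich \cite{Kontsevich} treated the Lie bracket, and D. Tamarkin \cite{Tamarkin} and T. Willwacher \cite{Willwacher} treated the action of the little discs operad. In the presence of a volume form, R. Campos \cite{Campos} treated the framed little discs operad, whose homology is the Batalin-Vilkovisky (BV) operad.

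The framed little discs operad is the genus zero part of the operad $\cM$ of Riemann surfaces,
$$\cM(n)\simeq\coprod_{g\geq 0}B\Gamma_{g,n+1},$$
where $\Gamma_{g,n+1}$ is the mapping class group of a surface of genus $g$ with $n+1$ boundary circles. By work of Costello \cite{Costello} and Kontsevich-Soibelman \cite{KS}, the chains on all of $\cM$ act on the Hochschild cochains of a finite dimensional Calabi-Yau algebra. This action is the algebraic form of the B-model. One would like to know what it becomes on multivector fields, and whether the surfaces of positive genus contribute anything.

The second question is familiar from string topology, where \cite{Campos} expected applications. Cohen-Godin \cite{CG} and Godin \cite{Godin} extended the BV algebra of Chas-Sullivan \cite{CS} on the homology $H_\bullet(LM)$ of a free loop space to an action of the homology of the moduli spaces of all genera. Wahl and Westerland \cite{WW} constructed such an action rationally, for simply connected $M$, using the Hochschild complex of a Poincar\'e duality model of $M$. Tamanoi \cite{Tamanoi} showed that Godin's operations vanish on stable classes. Non-trivial higher operations have been found by passing to a compactification of the moduli space \cite{Wahl}, and modulo $2$ by replacing $M$ with a classifying space \cite{Lahtinen}. To our knowledge, no rational homology class of a moduli space of positive genus was known to act non-trivially for a closed manifold of positive dimension.

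In this paper we answer both questions. The formulas in positive genus involve traces, so we work with the finite dimensional Koszul dual model of the formal disc in $\R^d$, $d\geq 1$ (compare \cite{Keller}). Thus $\Dpoly$ denotes the Hochschild cochain complex of the exterior algebra on $d$ generators, that is, the multidifferential operators of the odd affine space. Its cohomology is the space $\Tpoly$ of formal multivector fields on $\R^d$. Let $\Surf_\infty$ be a cofibrant resolution of the operad of chains on $\cM$, shifted so that a $k$-chain of genus $g$ acts with degree $2gd-k$. In Section \ref{sec:bimodule} we define an action of $\Surf_\infty$ on $\Tpoly$, which is given by the closed formula \eqref{eq:formula}, and we prove the first main Theorem.

\begin{theorem}\label{thm:formality}
There is a $\Surf_\infty$ quasi-isomorphism $\Tpoly\to\Dpoly$ which induces the HKR isomorphism in cohomology.
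\end{theorem}

In genus zero, formula \eqref{eq:formula} is the action by directed graphs with tadpoles used in \cite{Campos}. Each handle adds two vertices which carry the top degree multivector field dual to the volume form. The formula makes it possible to decide which operations survive in cohomology.

\begin{theorem}\label{thm:operations}
Let $g\geq 1$ and put $k_g=2gd+d(d+1)/2$.
\begin{enumerate}[(a)]
\item For all $n\geq1$ and $k<k_g$, the classes in $H_k(\Gamma_{g,n+1})$ act by zero on $\Tpoly=H(\Dpoly)$.
\item For $n=d(2g+d+1)$, some class $Z_g\in H_{k_g}(\Gamma_{g,n+1})$ acts by a non-zero operation.
\item This operation does not belong to the suboperad of $\End\Tpoly$ generated by the operations of genus less than $g$.
\end{enumerate}
\end{theorem}

For $d=1$ one can choose $Z_g\in H_{2g+1}(\Gamma_{g,2g+3})$ so that, on one vector field and $2g+1$ functions,
\begin{equation}\label{eq:line}
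Z_g(u\,\partial_t,f_1,\dots,f_{2g+1})=u\,f_1'\cdots f_{2g+1}'.
\end{equation}

We also show that the operations of connected surfaces with several outputs vanish in cohomology. Together with \eqref{eq:formula}, this computes the operations of all connected surfaces with at least one input and one output for the manifolds in the following statement.

\begin{corollary}\label{cor:string}
Let $M$ be a closed simply connected manifold with the rational homotopy type of a product of $d\geq 1$ odd spheres, for instance a simply connected compact Lie group of rank $d$. For every $g\geq 1$, with $n=d(2g+d+1)$, the string topology operation
$$H_{k_g}(\Gamma_{g,n+1};\Q)\otimes H_\bullet(LM;\Q)^{\otimes n}\to H_\bullet(LM;\Q)$$
that \cite{WW} associates to the model $H^\bullet(M;\Q)$ is non-zero.
\end{corollary}

Finally, the new operations do not depend on coordinates.

\begin{theorem}\label{thm:global}
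Let $M$ be a $d$-dimensional manifold with a volume form. The BV algebra structure of $\Tpoly(M)$ extends naturally to an action of the operad $H_\bullet(\cM)$, and Theorem \ref{thm:operations} holds for this action.
\end{theorem}

As in \cite{Campos,CW}, the formality morphism is obtained from a map of operadic bimodules. The new point is that configuration spaces are replaced by affine spaces of cohomology classes on the surface. The differential forms on these spaces come from regarding the exterior algebra as the cohomology of a torus and taking Chen's iterated integrals \cite{Chen} along straight loops.

Two matters are not addressed here. We globalize the operations in cohomology, but not the chain level statement of Theorem \ref{thm:formality}. Also, we do not compare the algebraic string operations of \cite{WW} with the geometric ones of \cite{Godin}.

\subsection{Notation and conventions}
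The ground field is $\R$, except in Corollary \ref{cor:string}. Gradings are cohomological and signs follow the Koszul rule. We write $\pm$ only where the sign plays no role. Operads have no operations of arity zero. By $C_\bullet$ we denote normalized smooth singular chains, with the shuffle product.

Let $\delta^m$ be the normalized chain complex of the standard $m$-simplex. For a cosimplicial complex $X$ we put $\Tot X=\Hom_\Delta(\delta,X)$. This is the product total complex of the normalization of $X$, so $\Tot$ preserves levelwise quasi-isomorphisms.

\section{Preliminaries}\label{sec:prelim}

\subsection{Multivector fields and multidifferential operators}
Let $V=\R^d$ and $A=\bigwedge V^*$, where the dual basis $\xi_1,\dots,\xi_d$ has degree $1$. The coefficient of $\xi_1\cdots\xi_d$ is a trace which makes $A$ a Frobenius algebra. For a finite dimensional vector space $L$ we put
$$A(L)=\bigwedge(L\otimes V^*),$$
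so that $A(\R^P)=A^{\otimes P}$ for a finite set $P$.

We have $\Tpoly=\R[[t_1,\dots,t_d]]\otimes A$ with $\xi_l=\partial/\partial t_l$. The complex $\Dpoly$ consists of the normalized Hochschild cochains of $A$. The trace identifies $A$ with $A^*[-d]$, whence
\begin{align*}
\Tpoly&=\cT[-d],& \cT&=\R[[t_1,\dots,t_d]]\otimes A^*,\\
\Dpoly&=(\Tot\cD)[-d],& \cD^m&=(A^{\otimes m+1})^*.
\end{align*}

For $a=(a^1,\dots,a^d)\in V$ let $e^a=\exp(\sum_l a^lt_l)$. A \emph{symbol} is a linear map $s(a)\colon A^{\otimes m+1}\to A^{\otimes n}$ which depends polynomially on $a=(a_1,\dots,a_n)\in V^n$. It defines a map $\cT^{\otimes n}\to\cD^m$, involving finitely many derivatives at the origin, by
$$e^{a_1}\zeta_1\otimes\dots\otimes e^{a_n}\zeta_n\mapsto(\zeta_1\otimes\dots\otimes\zeta_n)\circ s(a),\qquad \zeta_i\in A^*.$$
If $m=0$, it also defines a multidifferential operator $\cT^{\otimes n}\to\cT$ with constant coefficients, by the same formula multiplied by $e^{a_1+\dots+a_n}$.

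The HKR map $\cT\to\Tot\cD$ has the symbols
\begin{equation}\label{eq:hkr}
\alpha_0\otimes\dots\otimes\alpha_m\mapsto\pm\frac1{m!}\,\alpha_0\,(\iota_a\alpha_1)\cdots(\iota_a\alpha_m).
\end{equation}
It is a quasi-isomorphism because $A$ is free graded commutative \cite[Section 5.4]{Loday}.

\subsection{Surfaces}
A \emph{surface} $\Sigma$ is compact, connected and oriented. Its boundary consists of an output $\partial_0$ and of inputs $\partial_1,\dots,\partial_n$, with $n\geq1$. These circles are parametrized by $\R/\Z$, in such a way that $\partial_0=\partial_1+\dots+\partial_n$ in homology. We write $p_i\in\partial_i$ for the base points and $\din$ for the union of the inputs. A morphism of surfaces is an isotopy class of diffeomorphisms respecting the parametrizations. The automorphism group $\Gamma$ of a surface of genus $g$ is therefore $\Gamma_{g,n+1}$.

Put $L=H_1(\Sigma,\din)$, and let $D(\Sigma)$ be the top degree part of $A(L)$. For a finite set $Q\subset\partial_0$ put $\hat L=H_1(\Sigma,\din\cup Q)$. There is an exact sequence
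$$0\to L\to\hat L\to\R^Q\to0.$$
Given $\nu\in D(\Sigma)$ and $\alpha\in A^{\otimes Q}$, the product of $\nu$ with a lift of $\alpha$ to $A(\hat L)$ does not depend on the lift. We denote it by $\nu\alpha$.

Let $\Sigma''$ be obtained by gluing the outputs of surfaces $\Sigma_1,\dots,\Sigma_n$ to the inputs of $\Sigma$, and put $\Sigma'=\coprod\Sigma_i$. We use primes in the same way for the objects attached to these surfaces. The subspace $L'\subset L''\subset\hat L''$ satisfies $L''/L'=L$ and $\hat L''/L'=\hat L$. Hence $D(\Sigma'')=D(\Sigma')\otimes D(\Sigma)$. Since $\nu'\in D(\Sigma')$ annihilates $L'\otimes V^*$, we have the following rule.
\begin{equation}\label{eq:rule}
\parbox{0.84\textwidth}{\emph{Let $\Psi$ be an algebra morphism defined on $A(\hat L'')$. To compute $\Psi(\nu'\nu\alpha)$, it suffices to know $\Psi$ on $L'\otimes V^*$, and to know it on the other generators modulo $\Psi(L'\otimes V^*)$.}}
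\end{equation}

\subsection{Surface operads}\label{sec:surface operads}

\begin{defi}
A \emph{surface operad} is a functor $\cP$ from surfaces to complexes, together with natural maps $\cP(\Sigma)\otimes\bigotimes_i\cP(\Sigma_i)\to\cP(\Sigma'')$ and a unit attached to the cylinder. These data must be associative, unital and compatible with relabeling the inputs. Bimodules over surface operads are defined in the same way. A surface operad or bimodule is \emph{acyclic} if it is equipped with a quasi-isomorphism to the constant one, $\Sigma\mapsto\R$.
\end{defi}

Fix one surface $\Sigma_{g,n}$ of each genus and number of inputs. A surface operad $\cP$ gives a dg operad
$$|\cP|(n)=\bigoplus_{g\geq0}\big(\cP(\Sigma_{g,n})\otimes D(\Sigma_{g,n})\big)_{\Gamma_{g,n+1}},$$
and similarly for bimodules.

The factor $D$ is the usual determinant twist \cite{Costello,Godin,WW}, and here it only shifts degrees. Indeed, let $H$ be the first homology of the closed surface obtained by capping off $\Sigma$. The exact sequence $0\to H\to L\to\R^n\to\R\to0$ gives
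$$D(\Sigma)\cong\det(H\otimes V^*)\otimes(\det V^*)^{\otimes n}\otimes(\det V^*)^{-1}.$$
The intersection form identifies the first factor with $(\det V^*)^{\otimes 2g}$, which has even degree. So an action of $|\cP|$ on a complex $X$ amounts to an untwisted action on $X[-d]$ in which the degree of the operations of genus $g$ is raised by $2gd$. We pass between $\cT$, $\Tot\cD$ and $\Tpoly$, $\Dpoly$ in this way.

We use a variant of Tillmann's model \cite{Tillmann} for $\cM$. A planar tree $\tau$ with labeled leaves and a genus at each vertex gives a surface $\Sigma_\tau$, glued from the $\Sigma_{g,n}$. The trivial tree gives the cylinder. Let $T(\Sigma)$ be the set of pairs formed by a tree $\tau$ and a morphism $\Sigma_\tau\to\Sigma$. The simplicial set $[k]\mapsto T(\Sigma)^{k+1}$ is contractible and $\Gamma$ acts freely on it. The quotients form the operad $\cM$, by grafting of trees. The normalized chains $W(\Sigma)$ on this simplicial set form an acyclic surface operad, and $W(\Sigma)$ is a free resolution of $\R$ over $\Gamma$. We put $\Surf=|W|$ and fix a cofibrant resolution $\Surf_\infty\to\Surf$.

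\begin{lemma}\label{lem:acyclic}
Let $\cP$ be an acyclic surface operad. Then $|\cP\otimes W|\to\Surf$ is a surjective quasi-isomorphism. Consequently there is a morphism
$$\Surf_\infty\to|\cP\otimes W|\to|\cP|,$$
canonical up to homotopy. In homology it is induced by any equivariant, augmentation preserving chain map from a free resolution of $\R$ to $\cP(\Sigma)$.
\end{lemma}

\begin{proof}
Tensoring over $\Gamma$ with a free resolution preserves surjective quasi-isomorphisms. This gives the first claim and the lift of $\Surf_\infty\to\Surf$. The map $\cP(\Sigma)\otimes W(\Sigma)\to W(\Sigma)$ has an equivariant section, and its projection to $\cP(\Sigma)$ induces the map in homology. Any two augmentation preserving equivariant maps from a free resolution to $\cP(\Sigma)$ are equivariantly homotopic.
\end{proof}

\section{The Surface Braces operad}\label{sec:braces}

This section recalls the action of $\Surf_\infty$ on $\Dpoly$ in the form we need. Its description by arcs, or dually by Sullivan diagrams, is due to Tradler-Zeinalian \cite{TZ} and Kaufmann \cite{Kaufmann}. We organize it by means of the condensation of colored operads \cite{BB}.

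\subsection{Arc systems}
A boundary circle has \emph{color} $m\geq0$ if the points $j/(m+1)$ are marked on it. They divide it into open intervals numbered $0,\dots,m$.

\begin{defi}
Give $\partial_i$ the color $m_i$. An \emph{arc system} on $\Sigma$ is an isotopy class of families of disjoint embedded arcs going from the inputs to the output, with exactly one arc starting in each interval of each input. Endpoints move freely inside the intervals. The set of arc systems is denoted by $\Arc(\Sigma;m_1,\dots,m_n;m_0)$.
\end{defi}

Let $S$ and $S'$ be arc systems on $\Sigma$ and $\Sigma'$ whose colors agree along the gluing circles. Replace the arc of $S$ starting in a given interval by parallel copies, one for each arc of $S'$ ending there, and join the arcs. This defines an arc system $S''$ on $\Sigma''$, and this composition is associative.

A monotone map $f\colon[m]\to[m']$ defines an arc system on the cylinder. Its arcs avoid the segment between the base points, and the $j$-th arc ends in the interval $f(j)$. So $\Arc(\Sigma;m_1,\dots,m_n;m_0)$ is cosimplicial in $m_0$ and simplicial in the other colors.

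\subsection{The action on $\Dpoly$}
Let $S$ be an arc system. Denote by $P_{\rm in}$ and $Q$ the sets of marked points on the inputs and on the output. Let $R\subset\Sigma$ be the complement of thin open strips around the arcs. Collapsing the strips from their output ends retracts $\Sigma$ onto $R\cup\din$. Therefore $\hat L\cong H_1(R,P_{\rm in}\cup Q)$. Define
$$\rho_S\colon\hat L\to\R^{P_{\rm in}}$$
by sending a class in this last group to minus the part of its boundary lying in $P_{\rm in}$. We let $S\otimes\nu$ act as the transpose $\cD^{m_1}\otimes\dots\otimes\cD^{m_n}\to\cD^{m_0}$ of
\begin{equation}\label{eq:arc action}
A^{\otimes Q}\to A^{\otimes P_{\rm in}},\qquad\alpha\mapsto A(\rho_S)(\nu\alpha).
\end{equation}

This is the open topological field theory of the Frobenius algebra $A$, evaluated on $R$. On a component of $R$ which is a disc, \eqref{eq:arc action} multiplies the entries at the points of $Q$ and then comultiplies, since the copairing of $A$ is $\pm\prod_l(\xi_l\otimes1-1\otimes\xi_l)$. If some component is not a disc, then $\rho_S$ is not injective on $L$ and the result is zero, as is the Euler class of $A$. For the cylinder we recover the cosimplicial structure of $\cD$.

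\begin{lemma}
The maps \eqref{eq:arc action} are compatible with the composition of arc systems.
\end{lemma}

\begin{proof}
The surface $R''$ retracts onto $R\cup R'$. So a class $\gamma\in\hat L''$ can be written as $\gamma_0+\gamma'$ with $\gamma_0$ in $R$ and $\gamma'$ in $R'$. Then $\gamma'\in\hat L'$ is a lift of $\rho_S(\gamma_0)$, and $\rho_{S''}(\gamma)=\rho_{S'}(\gamma')$. Rule \eqref{eq:rule} gives
$A(\rho_{S''})(\nu'\nu\alpha)=A(\rho_{S'})\big(\nu'A(\rho_S)(\nu\alpha)\big)$.
\end{proof}

\begin{defi}
The \emph{Surface Braces operad} is the surface operad
$$\SBr(\Sigma)=\Tot\big(\R\Arc(\Sigma;-,\dots,-;\bullet)\otimes_{\Delta^n}\delta^{\otimes n}\big).$$
\end{defi}

An element $\phi\in\SBr(\Sigma)\otimes D(\Sigma)$ acts on $x_1,\dots,x_n\in\Tot\cD$ by the composite
\begin{equation}\label{eq:condense}
\delta\xrightarrow{\ \phi\ }(\R\Arc\otimes D)\otimes_{\Delta^n}\delta^{\otimes n}\xrightarrow{\ x_1\otimes\dots\otimes x_n\ }(\R\Arc\otimes D)\otimes_{\Delta^n}\cD^{\otimes n}\longrightarrow\cD.
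\end{equation}
The composition of $\SBr$ is given by the same formula. In this way $\Tot\cD$ is an algebra over $|\SBr|$.

\subsection{The homology of the Surface Braces operad}

\begin{lemma}\label{lem:contractible}
The surface operad $\SBr$ is acyclic.
\end{lemma}

\begin{proof}
The augmentation is induced by the map from $\Arc$ to a point. It suffices to show that the realization of $\Arc(\Sigma;-,\dots,-;m_0)$ is contractible for each $m_0$. Faces delete arcs and degeneracies double them. So a point of the realization is a system of disjoint, pairwise non-parallel arcs with positive weights, of total weight $1$ at each input. The starting points move freely in $\partial_i\setminus\{p_i\}$.

We allow the arcs to end in any given non-empty finite family of disjoint intervals of $\partial\Sigma\setminus\din$, and argue by induction on $n$. For $n=0$ the space is a point. For $n\geq1$, fix an arc $c$ from $\partial_1$ to one of the intervals, say $w$, and apply Hatcher's flow \cite{Hatcher} as follows.

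Put a weighted system in minimal position with $c$, and thicken its arcs to foliated bands whose widths are the weights. The bands cross $c$ with some total width $\ell$. For $s\in[0,1]$ let $c_s$ be the part of width $s\ell$ closest to $w$. Follow each leaf from its input until it first meets $c_s$. From there let it run alongside $c$ to $w$, and discard the rest of the leaf. The result is a weighted system with the same total weight at each input, which depends continuously on $s$ and on the original system. For $s=1$ it is disjoint from $c$.

Next, move the weight of the input $\partial_1$ linearly onto $c$. We have deformed the identity to a map into the subspace of systems in which $c$ has weight $1$. This subspace is the analogous space for $\Sigma$ cut along $c$, which has $n-1$ inputs. It is contractible by induction.
\end{proof}

By Lemma \ref{lem:acyclic}, $\Dpoly$ is a $\Surf_\infty$-algebra.

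\begin{remark}\label{rem:standard}
The induced operations in cohomology are those of \cite{Costello,KS,WW}. There the chains on $B\Gamma$ are modeled by black and white ribbon graphs, and such graphs marked by $\Sigma$ span a free resolution of $\R$ over $\Gamma$ \cite{Egas}. For a strict Frobenius algebra they act through Sullivan diagrams \cite{WW}. A Sullivan diagram is dual to an arc system with $m_0=0$, and it acts by the sum of the operations \eqref{eq:arc action} over all ways of adding marked points to the output. This is an equivariant, augmentation preserving chain map to $\SBr(\Sigma)$, so the last assertion of Lemma \ref{lem:acyclic} applies.
\end{remark}

\section{Operadic bimodule maps}\label{sec:bimodule}

Let $\Surf_\infty^{\rm bimod}$ be a cofibrant resolution of $\Surf_\infty$ as a bimodule over itself. Following \cite{Campos}, a $\Surf_\infty$ morphism between two algebras $X$ and $Y$ is a map of bimodules $\Surf_\infty^{\rm bimod}\to\Hom(X^{\otimes\bullet},Y)$. It is a quasi-isomorphism if the class of the unit is sent to one.

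\subsection{Affine spaces of periods}
Give the output of $\Sigma$ the color $m$. Let $P_m$ be the union of its set $Q$ of marked points with $\{p_1,\dots,p_n\}$, and let $e_1,\dots,e_n$ be the standard basis of $\R^n$.

\begin{defi}
The \emph{space of periods} of $\Sigma$ is
$$\E^m(\Sigma)=\big\{r=(r^1,\dots,r^n)\colon H_1(\Sigma,P_m)\to\R^n\text{ linear}\ \big|\ r(\partial_i)=e_i\text{ for }1\leq i\leq n\big\}.$$
\end{defi}

This is a non-empty affine space, because $\partial_1,\dots,\partial_n$ are linearly independent. Periods can be glued in two ways. In both, we regard the target $\R^{n_i}$ of the periods of $\Sigma_i$ as a summand of $\R^{n''}$.

First, let $S\in\Arc(\Sigma;m_1,\dots,m_n;m)$ and $r_i\in\E^{m_i}(\Sigma_i)$. The surface $\Sigma''$ retracts onto $R\cup\Sigma'$, and $R\cap\Sigma'$ is a union of intervals around the points of $P_{\rm in}$. Hence $\gamma\in H_1(\Sigma'',P''_m)$ is uniquely a sum $\gamma_0+\sum_i\gamma_i$ with $\gamma_0\in H_1(R,P_{\rm in}\cup Q)$ and $\gamma_i\in H_1(\Sigma_i,P_{m_i})$. We define $r''\in\E^m(\Sigma'')$ by
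\begin{equation}\label{eq:left}
r''(\gamma)=\sum_i r_i(\gamma_i).
\end{equation}

Second, let $r\in\E^m(\Sigma)$ and $r_i\in\E^0(\Sigma_i)$. Write $\gamma=\gamma_0+\sum_i\gamma_i$ with $\gamma_0\in H_1(\Sigma,P_m)$ and $\gamma_i\in H_1(\Sigma_i,P_0)$. Let $\kappa\colon\R^n\to\R^{n''}$ send $e_i$ to the sum of the basis vectors of $\R^{n_i}$. We define $r''\in\E^m(\Sigma'')$ by
\begin{equation}\label{eq:right}
r''(\gamma)=\kappa\,r(\gamma_0)+\sum_i r_i(\gamma_i).
\end{equation}
Here the decomposition is unique up to moving multiples of a gluing circle from one side to the other. This does not affect $r''(\gamma)$, since $\kappa r$ and $r_i$ agree on the $i$-th gluing circle.

Formula \eqref{eq:left} is associative with respect to the composition of arc systems, because $R''$ retracts onto $R\cup R'$. In particular $\E^\bullet(\Sigma)$ is a cosimplicial affine space. Formula \eqref{eq:right} is associative and commutes with \eqref{eq:left}, as one sees by cutting $\gamma$ along both families of gluing circles. Its unit is the period of the cylinder which vanishes on the segment between the base points. Put
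$$\Per(\Sigma)=C_\bullet(\E^0(\Sigma)),\qquad\KPer(\Sigma)=\Tot C_\bullet(\E^\bullet(\Sigma)).$$

\begin{proposition}\label{prop:bimodule}
$\Per$ is an acyclic surface operad, and $\KPer$ is an acyclic $\SBr$-$\Per$ bimodule.
\end{proposition}

\begin{proof}
The composition of $\Per$ and its right action are given by \eqref{eq:right}. The left action is obtained from \eqref{eq:left} as in \eqref{eq:condense}. The augmentations are induced by the maps $\E^m(\Sigma)\to\mathrm{pt}$, and they respect all these structures. They are quasi-isomorphisms since affine spaces are contractible.
\end{proof}

\subsection{A representation on $\Dpoly\oplus\Tpoly$}
We have $\hat L=H_1(\Sigma,P_m)/\langle\partial_1,\dots,\partial_n\rangle$. As $r(\partial_i)$ is constant on $\E^m(\Sigma)$, every $\gamma\in\hat L$ gives $1$-forms $dr^j(\gamma)$ on $\E^m(\Sigma)$. Let $b(\gamma)\in\R^n=H_0(\din)$ be minus the part of $\partial\gamma$ lying on the inputs. For $a\in V^n$ we define an algebra morphism
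$$\Phi_a\colon A(\hat L)\to\Omega(\E^m(\Sigma))\otimes A^{\otimes n}$$
on generators by
\begin{equation}\label{eq:Phi}
\Phi_a(\gamma\otimes\lambda)=\sum_{j=1}^n\lambda(a_j)\,dr^j(\gamma)+b(\gamma)\otimes\lambda,\qquad\gamma\in\hat L,\ \lambda\in V^*.
\end{equation}
To a chain $c\in C_\bullet(\E^m(\Sigma))$ and $\nu\in D(\Sigma)$ we associate the symbol
\begin{equation}\label{eq:symbol}
A^{\otimes m+1}\to A^{\otimes n},\qquad\alpha\mapsto\int_c\Phi_a(\nu\alpha).
\end{equation}
This construction is natural in $\Sigma$. It vanishes on boundaries, because the forms have constant coefficients.

\begin{proposition}\label{prop:representation}
The symbols \eqref{eq:symbol} define an action of $|\Per|$ on $\cT$ and a map of bimodules
$$
\begin{tikzcd}[column sep=0.5em]
{|\SBr|}\arrow{d}&\circlearrowright&{|\KPer|}\arrow{d}&\circlearrowleft&{|\Per|}\arrow{d}\\
\End(\Tot\cD)&\circlearrowright&\Hom(\cT^{\otimes\bullet},\Tot\cD)&\circlearrowleft&\End\cT.
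\end{tikzcd}
$$
\end{proposition}

\begin{proof}
Fix $a''\in V^{n''}$. Let $\Phi'$ be the product of the morphisms \eqref{eq:Phi} of the surfaces $\Sigma_i$. Let $\Phi''$ be the morphism of $\Sigma''$, pulled back along one of the two gluing maps. In each case we write $\gamma=\gamma_0+\gamma'$ with $\gamma'=\sum_i\gamma_i$.

For the gluing \eqref{eq:left} we have $\Phi''(\gamma\otimes\lambda)=\Phi'(\gamma'\otimes\lambda)$, and $\gamma'\in\hat L'$ is a lift of $\rho_S(\gamma_0)$. By \eqref{eq:rule},
$$\Phi''(\nu'\nu\alpha)=\Phi'\big(\nu'A(\rho_S)(\nu\alpha)\big).$$
By Fubini's theorem, the maps $C_\bullet(\E^m(\Sigma))\otimes D(\Sigma)\to\Hom(\cT^{\otimes n},\cD^m)$ therefore commute with the action of arc systems. In particular they are cosimplicial. Applying $\Tot$ gives the middle map and shows that it respects the left actions.

For the gluing \eqref{eq:right}, let $a_i$ be the sum of the entries of $a''$ belonging to $\Sigma_i$. Then
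$$\Phi''(\gamma\otimes\lambda)=\sum_{i=1}^n\lambda(a_i)\,dr^i(\gamma_0)+\Phi'(\gamma'\otimes\lambda),$$
and $\gamma'$ is a lift of $b(\gamma_0)$. By \eqref{eq:rule},
$$\Phi''(\nu'\nu\alpha)=\big(\id\otimes\Phi'(\nu'\,-)\big)\big(\Phi_a(\nu\alpha)\big).$$
The right hand side is the symbol of the composite, since the operator attached to $\Sigma_i$ produces the factor $e^{a_i}$. For $m=0$ this shows that $|\Per|$ acts on $\cT$. For general $m$ it shows that the middle map respects the right actions.
\end{proof}

By Lemma \ref{lem:acyclic}, $\Tpoly$ is a $\Surf_\infty$-algebra.

\subsection{Proof of Theorem \ref{thm:formality}}
Tensor the bimodule of Proposition \ref{prop:bimodule} with $W$. The augmentations give a map of bimodules
$$
\begin{tikzcd}[column sep=0.5em]
{|\SBr\otimes W|}\arrow{d}&\circlearrowright&{|\KPer\otimes W|}\arrow{d}&\circlearrowleft&{|\Per\otimes W|}\arrow{d}\\
\Surf&\circlearrowright&\Surf&\circlearrowleft&\Surf.
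\end{tikzcd}
$$
As in Lemma \ref{lem:acyclic}, the three arrows are surjective quasi-isomorphisms. We have already lifted $\Surf_\infty\to\Surf$ along the outer two, so the middle one is a map of $\Surf_\infty$-bimodules. Lift $\Surf_\infty^{\rm bimod}\to\Surf$ along it. Composing with the augmentation of $W$ and with Proposition \ref{prop:representation}, we obtain a $\Surf_\infty$ morphism
$$\Surf_\infty^{\rm bimod}\to|\KPer\otimes W|\to|\KPer|\to\Hom(\cT^{\otimes\bullet},\Tot\cD).$$

The class of the unit is represented by any cycle of augmentation $1$ in $\KPer$ of the cylinder. We take the cycle $\mathbf 1$ given by the following cosimplicial affine map. It sends a point $(s_0,\dots,s_m)$ of the standard simplex to the period which vanishes on the segment between the base points and has value $s_j$ on the $j$-th interval of the output. Put $u_j=s_0+\dots+s_{j-1}$. The symbol of $\mathbf 1$ is
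$$\alpha_0\otimes\dots\otimes\alpha_m\mapsto\int_{0\leq u_1\leq\dots\leq u_m\leq1}\alpha_0\prod_{j=1}^m(\alpha_j+du_j\,\iota_a\alpha_j).$$
This is the HKR map \eqref{eq:hkr}, which is a quasi-isomorphism.\qed

\section{The operations in cohomology}\label{sec:cohomology}

\subsection{A closed formula}
Glue to $\Sigma$ a sphere with $n+1$ holes which contains a tree joining the base points. This identifies $H_1(\Sigma,P_0)$ with the first homology of a closed surface of genus $g+n$, and gives it a $\Gamma$-invariant symplectic form. Choose an integral symplectic basis
$$\partial_1,\dots,\partial_n,\quad\gamma_1,\dots,\gamma_{2g},\quad\pi_1,\dots,\pi_n,$$
where the $\gamma_s$ are closed curves giving a symplectic basis of $H$, and $\pi_i$ is a path from $p_i$ to $p_0$, dual to $\partial_i$. On $\E^0(\Sigma)$ put
$$x_s^j=dr^j(\gamma_s),\qquad h_i^j=dr^j(\pi_i).$$

We have $b(\gamma_s)=0$ and $b(\pi_i)=e_i$, and $L$ has the basis formed by the $\gamma_s$ and the $\pi_i-\pi_{i+1}$. So, for the generator $\nu$ determined by the volume form, $\Phi_a(\nu\alpha)$ is a product of two factors. The first is
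$$\beta(a)=\prod_{s=1}^{2g}\prod_{l=1}^d\Big(\sum_j a_j^l\,x_s^j\Big).$$
The second is the iterated coproduct of $\alpha$, in which $e_i\otimes\xi_l$ is replaced by $e_i\otimes\xi_l+\sum_ja_j^lh_i^j$. After transposing, a chain $c$ acts on multivector fields by
\begin{equation}\label{eq:formula}
\pm\int_c\mu\circ\prod_{s=1}^{2g}\prod_{l=1}^d\Big(\sum_jx_s^j\frac{\partial}{\partial t_l^{(j)}}\Big)\circ\exp\Big(\pm\sum_{i,j,l}h_i^j\frac{\partial}{\partial t_l^{(j)}}\frac{\partial}{\partial\xi_l^{(i)}}\Big).
\end{equation}
Here $\mu$ is the wedge product of the $n$ arguments, and a superscript $(j)$ indicates the argument which is differentiated. In genus zero, expanding the exponential gives a sum over directed graphs with tadpoles. In particular the pair of pants acts by the wedge product, and the Dehn twist of the cylinder acts by the divergence, up to sign.

For $I\subset\{1,\dots,n\}\times\{1,\dots,d\}$ put
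$$\omega_I(a)=\beta(a)\prod_{(i,l)\in I}\Big(\sum_ja_j^l\,h_i^j\Big).$$
Let $G$ be the group of symplectic automorphisms of $H_1(\Sigma,P_0)$ which fix every $\partial_i$. The group $\Gamma$ acts on $\E^0(\Sigma)$ through $G$. An element of $G$ acts with determinant $1$ on $H$, and it changes $\pi_i$ by a combination of the $\gamma_s$ and $\partial_j$. The resulting change in $\sum_ja_j^lh_i^j$ is annihilated by $\beta(a)$. Hence $\omega_I(a)$ is a closed $G$-invariant form on a contractible manifold, and it defines a class in $H^{2gd+|I|}(\Gamma)$.

\begin{proposition}\label{prop:cohomology}
A class $Z\in H_k(\Gamma)$ acts on $H(\Dpoly)=\Tpoly$ by
$$Z(e^{a_1}\zeta_1,\dots,e^{a_n}\zeta_n)=e^{a_1+\dots+a_n}\sum_{|I|=k-2gd}\pm\langle\omega_I(a),Z\rangle\ \mu\,\partial_I(\zeta_1\otimes\dots\otimes\zeta_n),$$
where $\zeta_i\in A$ and $\partial_I=\prod_{(i,l)\in I}\partial/\partial\xi_l^{(i)}$. This operation vanishes if and only if $\langle\omega_I(a),Z\rangle=0$ for all $I$ and $a$.
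\end{proposition}

\begin{proof}
The formula follows from Theorem \ref{thm:formality}, Lemma \ref{lem:acyclic} and \eqref{eq:formula}. If $\zeta_i=\prod_{(i,l)\in I}\xi_l$ for every $i$, then only the summand indexed by $I$ survives.
\end{proof}

\subsection{Vanishing in low degrees}
From now on $g\geq1$. Our basis gives a decomposition $G=\Sp(H)\ltimes N$. Here $N$ is the unipotent radical of the parabolic subgroup of $\Sp(2g+2n)$ stabilizing $\langle\partial_1,\dots,\partial_n\rangle$. Let $r_0$ be the period which vanishes on all $\gamma_s$ and $\pi_i$. It is fixed by $\Sp(H)$, so its orbit gives a $G$-equivariant map of contractible manifolds
$$N=G/\Sp(H)\to\E^0(\Sigma).$$
We may therefore compute the class of $\omega_I(a)$ on $N$. There it is an element of the Chevalley-Eilenberg complex $(\bigwedge\fn^*)^{\Sp(H)}$ of the Lie algebra $\fn$ of $N$.

We keep the names $x_s^j$ and $h_i^j$ for the values of these forms at $1\in N$. On $X\in\fn$ they are minus the coefficients of $\partial_j$ in $X\gamma_s$ and $X\pi_i$. They span $\fn^*$, with the only relation $h_i^j=h_j^i$. The Chevalley-Eilenberg differential is
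$$dx_s^j=0,\qquad dh_i^j=\theta_{ij}:=\pm\sum_{s=1}^g\big(x_s^i\,x_{g+s}^j+x_s^j\,x_{g+s}^i\big).$$
We give $x$ the bidegree $(1,0)$ and $h$ the bidegree $(0,1)$. Then $d$ has bidegree $(2,-1)$, and $\omega_I(a)$ has bidegree $(2gd,|I|)$.

\begin{lemma}\label{lem:kostant}
If $H^{p,q}(\fn)^{\Sp(H)}\neq0$, then $p=2ge$ and $q\geq e(e+1)/2$ for some integer $e\geq0$.
\end{lemma}

\begin{proof}
The Levi subgroup is $\GL_n\times\Sp(H)$, and it preserves the bigrading. In standard coordinates, the $x_s^j$ are dual to the root vectors with roots $\epsilon_j\pm\eta_1,\dots,\epsilon_j\pm\eta_g$, and $h_i^j$ is dual to the one with root $\epsilon_i+\epsilon_j$.

By Kostant's theorem \cite{Kostant}, $H(\fn)$ is represented by a direct sum of irreducible Levi submodules of $\bigwedge\fn^*$. Each of them is generated by a monomial whose factors correspond to the inversion set of an element of the Weyl group. Such a set contains every root which is a sum of two of its elements.

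If $\Sp(H)$ acts trivially on one of these submodules, then it preserves the span of the factors of the monomial. So, for each $j$, the monomial contains all the $x_s^j$ or none of them. Suppose that it contains all of them for exactly $e$ indices $j$. If $i\leq j$ are among these indices, it also contains $h_i^j$, because $\epsilon_i+\epsilon_j=(\epsilon_i+\eta_1)+(\epsilon_j-\eta_1)$.
\end{proof}

Thus $\omega_I(a)$ is exact if $|I|<d(d+1)/2$. This proves Theorem \ref{thm:operations}(a).

\subsection{Non-vanishing}
Now let $n=d(2g+d+1)$. For $y,z\in\R^n$ write $h(y,z)=\sum y_iz_jh_i^j$ and $\theta(y,z)=\sum y_iz_j\theta_{ij}$. We regard $a$ as a list of $d$ vectors $a^1,\dots,a^d\in\R^n$ and put
$$\omega(a)=\beta(a)\prod_{1\leq l\leq l'\leq d}h(a^l,a^{l'})\in\bigwedge\fn^*.$$
This cocycle has degree $k_g$, and it is a linear combination of the $\omega_I(a)$. By Proposition \ref{prop:cohomology}, Theorem \ref{thm:operations}(b) will follow if its class in $H^{k_g}(\Gamma)$ is non-zero for some $a$.

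Let $K\subset\bigwedge\fn^*$ be spanned by the monomials in which each of the indices $1,\dots,n$ appears exactly once. This is the weight space of weight $(1,\dots,1)$ for $\GL_n$, so it is a direct summand of the complex.

\begin{lemma}\label{lem:multilinear}
The span of the classes of the $\omega(a)$ in $H(\fn)$ contains a non-zero element of $H(K)$.
\end{lemma}

\begin{proof}
Consider the subalgebra of $\fn$ on which $x_s^j$ and $h_i^j$ vanish whenever $j>d$. For $a^l=e_l$, the form $\omega(a)$ restricts to a non-zero form of top degree on this subalgebra. Such a form on a nilpotent Lie algebra is not exact. So the span is non-zero.

The span is a polynomial representation of $\GL_n$, homogeneous of degree $2gd+d(d+1)=n$. By Schur-Weyl duality, every non-zero representation of this kind has a non-zero weight space of weight $(1,\dots,1)$.
\end{proof}

We detect these classes on a configuration space. Let $X$ be a smooth projective complex curve of genus $g$ with one point removed. Trivialize its tangent bundle, and replace the points of a configuration by small boundary circles. This gives a homomorphism $\pi_1\Conf_n(X)\to\Gamma$. Its image acts trivially on $H$, so it acts on $H_1(\Sigma,P_0)$ through the lattice $N_\Z\subset N$ of integral matrices. We obtain a map $H(\fn)\to H(\Conf_n(X))$, which on $\Sp(H)$-invariants factors through $H(\Gamma)$.

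\begin{proposition}\label{prop:detect}
In each bidegree, the map $H^{p,q}(K)\to H^{p+q}(\Conf_n(X))$ is injective.
\end{proposition}

\begin{proof}
We use the Leray spectral sequence of the inclusion $\Conf_n(X)\to X^n$, as described by Totaro \cite{Totaro}. The algebra $E_2$ is generated by $H(X^n)$ and by classes $G_{ij}=G_{ji}$ of bidegree $(0,1)$, dual to the small loops around the diagonals. The differential $d_2G_{ij}$ is the class of the diagonal. As a vector space,
$$E_2=\bigoplus_J\ \bigotimes_{B\in J}H(X)\otimes H^{|B|-1}(\Conf_B(\R^2)),$$
where $J$ runs over the partitions of $\{1,\dots,n\}$ into blocks.

Totaro's weight argument shows that $E_3=E_\infty$. Namely, this is a spectral sequence of mixed Hodge structures \cite{Saito}. Since only one point was removed, $H^1(X)$ is pure of weight $1$, and $H^2(X)=0$. Hence $E_2^{p,q}$ is pure of weight $p+2q$, and $d_r$ can be non-zero only for $r=2$.

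Call a block \emph{good} if it is a singleton decorated by $H^1(X)$ or a pair decorated by $H^0(X)$. Let $K'\subset E_2$ be spanned by the terms all of whose blocks are good, and let $K''$ be spanned by the other terms. The differential $d_2$ splits a block decorated by $H^0(X)$ into two blocks decorated by $H^1(X)$. On a block decorated by $H^1(X)$ it gives zero, because $H^2(X)=0$. So $K'$ is a subcomplex. If a block which is not good is split, then it has at least three elements, and one of the two new blocks is again not good. So $K''$ is a subcomplex too, and
$$E_\infty=H(K')\oplus H(K'').$$

The nilmanifold $Y=N_\Z\backslash N$ is a principal torus bundle over a torus $T$. The $x_s^j$ form a basis of $H^1(T)$, and the $h_i^j$ with $i\leq j$ form a basis of the first cohomology of the fiber. The second page of the Leray spectral sequence of $Y\to T$ is the complex $\bigwedge\fn^*$. A cocycle of bidegree $(p,q)$ represents a class in the $p$-th step of the Leray filtration, whose leading term is that cocycle.

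We need two standard formulas for the action of braids on homology. First, pushing the $j$-th boundary circle along a loop $c$ sends $\gamma_s$ to $\gamma_s\pm\langle c,\gamma_s\rangle\partial_j$. So the homomorphism $\pi_1\Conf_n(X)\to\pi_1T$ factors through $\pi_1X^n$. Since $Y\to T$ is a fibration of aspherical spaces, we can realize our homomorphisms by a commutative square
$$
\begin{tikzcd}
\Conf_n(X)\arrow{r}\arrow{d}&Y\arrow{d}\\
X^n\arrow{r}&T.
\end{tikzcd}
$$
The induced morphism of differential algebras $\bigwedge\fn^*\to E_2$ sends $x_1^j,\dots,x_{2g}^j$ to a basis of $H^1$ of the $j$-th factor of $X^n$.

Second, the small loop around the diagonal of the points $i$ and $j$ is, up to inversion, the Dehn twist around both points divided by the twists around each of them. It acts by
$$\gamma\mapsto\gamma\pm\big(\langle\gamma,\partial_i\rangle\partial_j+\langle\gamma,\partial_j\rangle\partial_i\big).$$
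Therefore $h_i^j$ is sent to $\pm G_{ij}$ for $i\neq j$, and $h_i^i$ is sent to $0$.

It follows that $K$ is mapped isomorphically onto $K'$. So a non-zero class in $H^{p,q}(K)$ is sent to a class with non-zero leading term in $E_\infty^{p,q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operations}]
Part (a) was proved above. Part (b) follows from Lemma \ref{lem:multilinear} and Proposition \ref{prop:detect}.

For (c), formula \eqref{eq:formula} shows that an operation of genus $g'$ transforms under linear changes of coordinates by the $2g'$-th power of the determinant. If it comes from a class of degree $k'$, it has degree $2g'd-k'$. So, in an expression of $Z_g$ as a sum of composites, we may discard all composites except those of total genus $g$ and total degree $k_g$. If all factors of such a composite have genus less than $g$, then at least two of them have positive genus. By (a), the composite vanishes unless its total degree is at least $2gd+d(d+1)$, which exceeds $k_g$.
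\end{proof}

\begin{proof}[Proof of formula \eqref{eq:line}]
Let $d=1$ and $n=2g+2$. Then $\omega(a)$ is a non-zero multiple of $\theta(a,a)^gh(a,a)$. The coefficient of $a_1\cdots a_n$ in $\omega(a)$ has a non-zero leading term in $H(K')$. Every other coefficient omits one of the indices, so its leading term lies in $H(K'')$. We can therefore choose a class $Z_g$, coming from $\Conf_n(X)$, with $\langle\omega(a),Z_g\rangle=a_1\cdots a_n$. We have
$$d\big(\theta(a,a)^{g-1}h(e_1,a)\,h(a,a)\big)=\theta(a,a)^{g-1}\theta(e_1,a)\,h(a,a)-\theta(a,a)^gh(e_1,a).$$
Hence $\partial\omega/\partial a_1$ is cohomologous to $n\,\omega_I(a)$ for $I=\{(1,1)\}$, and $\langle\omega_I(a),Z_g\rangle=a_2\cdots a_n/n$. After rescaling $Z_g$, Proposition \ref{prop:cohomology} gives \eqref{eq:line}.
\end{proof}

\begin{remark}
The form $\theta(a,a)^gh(a,a)$ is of Godbillon-Vey type: $\theta(a,a)$ is exact, and its $(g+1)$-st power vanishes identically. It is the volume form of a Heisenberg group. For $a=(1,\dots,1)$ it gives one of the classes that occur in the cohomology of the unordered configuration spaces of $X$, computed in \cite{BC}.
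\end{remark}

\subsection{String topology}
The field theories of \cite{Costello,KS,WW} also have operations for surfaces with several outputs. The definitions of $\Arc$, $\SBr(\Sigma)$, $\E^m$ and $\KPer(\Sigma)$, and the maps \eqref{eq:arc action} and \eqref{eq:symbol}, make sense for these surfaces, with one cosimplicial index for each output. The proof of Lemma \ref{lem:contractible}, Remark \ref{rem:standard} and the proof of the compatibility of \eqref{eq:symbol} with \eqref{eq:left} did not use that $\Sigma$ has a single output.

\begin{proposition}\label{prop:outputs}
If a connected surface has at least one input and at least two outputs, then the homology of its mapping class group acts by zero on $H(\Dpoly)$.
\end{proposition}

\begin{proof}
It suffices to evaluate the operations on cocycles in the image of the HKR map. There they are given by \eqref{eq:symbol} and by an equivariant, augmentation preserving chain map
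$$F\to\SBr(\Sigma)\to\KPer(\Sigma),$$
where $F$ is a free resolution of $\R$ and the second arrow is the action on $(\mathbf 1,\dots,\mathbf 1)$. Any other such map $F\to\KPer(\Sigma)$ is homotopic to this one.

Let $\gamma$ be the class of one of the outputs. The condition $r(\gamma)=0$ defines non-empty invariant affine subspaces of the spaces of periods, which are preserved by the cosimplicial maps. So we may assume that $F$ is sent to the totalization of their chains. On these subspaces $\Phi_a$ vanishes on $\gamma\otimes V^*$. As $\gamma$ is a non-zero element of $L$, we get $\Phi_a(\nu)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:string}]
The algebra $H^\bullet(M;\Q)$ is exterior on $d$ generators of odd degrees, and it is a Poincar\'e duality model of $M$. Its Hochschild homology is $H^\bullet(LM;\Q)$ \cite{Jones}. By Remark \ref{rem:standard}, the string operations are those of Section \ref{sec:braces} for this algebra.

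After extending scalars to $\R$, the algebra differs from $A$ only by even shifts in the degrees of the generators. These shifts change no signs. All our maps are homogeneous for the grading which counts the occurrences of each generator. So the operations are given by Propositions \ref{prop:cohomology} and \ref{prop:outputs}, restricted to polynomial multivector fields. A non-zero multidifferential operator is non-zero on polynomials, and Theorem \ref{thm:operations}(b) concludes the proof.
\end{proof}

For example, let $M=S^3$. The function $1$ corresponds to the class $[S^3]$ of the constant loops, the vector field $\partial_t$ to the class of a point, and $t$ to a generator of $H_5(LS^3;\R)$. Formula \eqref{eq:line} gives $Z_g([\mathrm{pt}],t,\dots,t)=\pm[S^3]$ for every $g$.

\section{Globalization}\label{sec:global}

To prove Theorem \ref{thm:global} we show that the operations of Proposition \ref{prop:cohomology} are invariant under volume preserving changes of coordinates. This follows from a relation in the operad $H_\bullet(\cM)$. Let $\Delta$ and $[\ ,\ ]$ be the BV operator and the bracket in its genus zero part.

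\begin{lemma}\label{lem:derivation}
In any $H_\bullet(\cM)$-algebra and for any element $w$, the operator $[\Delta w,-]$ is a derivation of all the operations.
\end{lemma}

\begin{proof}
Let $Z\in H_k(\Gamma_{g,n+1})$. Let $\Theta\in H_{k+1}(\Gamma_{g,n+2})$ be the class which measures the failure of $[x,-]$ to be a derivation of $Z$, where $x$ is an additional input:
$$\Theta=[x,-]\circ Z-(-1)^k\sum_{i=1}^nZ\circ_i[x,-].$$
We must show that inserting $\Delta$ at the input $x$ annihilates $\Theta$.

The Dehn twist around the input $x$ is central in $\Gamma_{g,n+2}$. The quotient $\Gamma^*$ is the mapping class group of $\Sigma_{g,n}$ with a puncture. Insertion of $\Delta$ is the projection to $H_\bullet(\Gamma^*)$ followed by the transfer of the circle bundle $B\Gamma_{g,n+2}\to B\Gamma^*$. So it suffices to show that $\Theta$ vanishes in $H_\bullet(\Gamma^*)$.

By the Birman exact sequence, $B\Gamma^*$ is the total space of the universal surface bundle over $B\Gamma_{g,n+1}$. Its fiberwise boundary is $B\Gamma_{g,n+1}\times\partial\Sigma_{g,n}$. Modulo the twist around $x$, the bracket is the class of a puncture going once around a cylinder. Thus the image of $\Theta$ is
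$$\pm Z\times(\partial_0-\partial_1-\dots-\partial_n).$$
This cycle bounds the restriction of the universal surface bundle to a cycle representing $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The operations of Proposition \ref{prop:cohomology} are multidifferential operators with constant coefficients. They therefore define an action of $H_\bullet(\cM)$ on the smooth multivector fields of any open subset of $\R^d$.

If $d\geq2$, every divergence free polynomial vector field is the divergence of a polynomial bivector field. By Lemma \ref{lem:derivation}, its Lie derivative is a derivation of all the operations. If $d=1$, such a vector field is constant and the same conclusion is clear.

The value of an operation at a point depends only on finite jets of its arguments. The group of jets of a given order of volume preserving diffeomorphisms fixing the origin is connected, being an extension of $\mathrm{SL}_d(\R)$ by a unipotent group. Its Lie algebra consists of jets of divergence free polynomial vector fields. Together with translation invariance, this shows that the operations commute with all volume preserving local diffeomorphisms.

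The manifold $M$ is covered by charts in which its volume form is $dt_1\cdots dt_d$. The operations defined in these charts agree on overlaps, so they define the required action on $\Tpoly(M)$. The assertions of Theorem \ref{thm:operations} are local, so they hold for this action.
\end{proof}

\end{document}
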